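\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\p}{\mathbf p}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Supersonic Plane Couette Flow for the Boltzmann Equation:\\ Instability and Travelling Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study a hard-sphere gas between two diffusely reflecting plates with arbitrary constant temperatures and parallel tangential velocities. The planar steady flow is known to be stable when the shear and the temperature difference are small. We prove that at small Knudsen number, in a long enough channel, it is linearly and nonlinearly unstable as soon as one plate is supersonic relative to the hottest layer of the gas. This condition is necessary and sufficient for some two-dimensional Fourier mode to keep a positive growth rate as the Knudsen number tends to zero. Under the same condition, non-planar travelling waves bifurcate from the planar flow. Consequently the steady Couette problem with prescribed mass and wall data can have more than one solution. The main step is the convergence of the unstable spectrum of the linearized Boltzmann equation with diffuse reflection to that of the linearized compressible Euler equations, at any Mach number and temperature ratio.
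\end{abstract}

\tableofcontents

\section{Introduction}

We study a gas of hard spheres in the channel $\Omega=(\R/\ell\mathbb Z)_x\times(-1,1)_y\times\mathbb T_z$. The plates $y=\pm1$ slide in the $x$-direction with velocities $U_-<U_+$ and have constant temperatures $T_\pm>0$. No smallness is imposed on these data. With $v=(v_1,v_2,v_3)$ and Knudsen number $\eps>0$, the distribution function satisfies
\begin{equation}\label{BE}
\left\{\begin{aligned}
&\partial_tF+v\cdot\nabla_{\mathbf x}F=\eps^{-1}Q(F,F),\qquad \frac1{|\Omega|}\int_\Omega\int_{\R^3}F\,dvd\mathbf x=1,\\
&F\big|_{y=\pm1,\ \pm v_2<0}=\mathcal PF:=\mathcal M_\pm\,\mathcal J_\pm F,
\end{aligned}\right.
\end{equation}
where
\[
\mathcal M_\pm=\frac1{2\pi T_\pm^2}e^{-|v-U_\pm e_1|^2/2T_\pm},\qquad
\mathcal J_\pm F=\int_{\pm v_2>0}F|_{y=\pm1}\,|v_2|\,dv .
\]
The collision operator is $Q(F,G)=Q_+(F,G)-\frac12(F\nu[G]+G\nu[F])$, with
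\[
Q_+(F,G)=\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\mathbf n|\,F(v')G(v_*')\,d\mathbf n\,dv_*,\qquad
\nu[F]=2\pi\int_{\R^3}|v-v_*|F(v_*)\,dv_*,
\]
$v'=v-[(v-v_*)\cdot\mathbf n]\mathbf n$ and $v_*'=v+v_*-v'$. For hard spheres $Q_+$ is symmetric.

The rigorous stability theory of kinetic Couette flow concerns weak driving. Duan--Liu--Yang~\cite{DLY} constructed the steady flow for Maxwell molecules at small wall speed and proved its stability under planar perturbations. Esposito--Guo--Kim--Marra~\cite{EGKM} treated small variations of the wall temperature. Chang--Zhong~\cite{CZ} combined the two effects in the three-dimensional channel and proved existence, local uniqueness and asymptotic stability for all cutoff potentials. See \cite{DLSY} for the diffusive limit. Esposito--Lebowitz--Marra~\cite{ELM} constructed planar flows near the Navier--Stokes profile as $\eps\to0$, again for small wall speed and temperature difference. For large data, Arkeryd--Nouri~\cite{AN00} obtained weak $L^1$ solutions in a slab, with no information on uniqueness or stability. Bifurcating Boltzmann solutions are known for the Taylor--Couette and B\'enard problems \cite{AN06,AEMN}, where they are driven by curvature or gravity and stay near a global Maxwellian.

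It is natural to ask whether plane Couette flow remains stable and unique under strong shear. In an incompressible fluid it is linearly stable at every Reynolds number~\cite{Rom}. For a compressible fluid, asymptotic and numerical studies find unstable acoustic modes at supersonic speeds \cite{Gl,DEH,HZ}. The effect of rarefaction has been computed with BGK and moment models \cite{Zou,PO}. For supersonic boundary layers, acoustic modes of the Euler equations were constructed rigorously in \cite{MWWZ}. We know of no earlier proof that the Boltzmann flow between sliding plates loses stability or uniqueness. We prove here that it loses both.

\medskip
\noindent\textbf{Notation.} All functions below are independent of $z$ and even in $v_3$. Solutions are continuous off $\{v_2=0\}$ and satisfy the equation along characteristics. We write $\jv=(1+|v|^2)^{1/2}$. The norm and inner product of $L^2_v$ are $|\cdot|_2$ and $\langle\cdot,\cdot\rangle$, and $\|\cdot\|$ is the norm of $L^2_{y,v}$ or $L^2_y$. The outgoing and incoming sets $\gamma_+$ and $\gamma_-$ at $y=\pm1$ carry the measure $|v_2|dv$, with $L^2$ norms $|\cdot|_{\gamma_\pm}$. A function $S$ is \emph{conservative} if $\int(1,v,|v|^2)S\,dv=0$. Constants in $C$, $\lesssim$ and $O(\cdot)$ may depend on the wall data. They do not depend on $\eps$ unless this is stated.

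\medskip
The viscosity and heat conductivity of hard spheres are $\mu=\mu_0\sqrt T$ and $\kappa=\kappa_0\sqrt T$; see \eqref{flux}. The Navier--Stokes Couette profile $(\rho,u,T)(y)$ solves
\begin{equation}\label{NS}
\rho T=p,\quad \mu u'=\tau,\quad \kappa T'+\tau u=q,\qquad (u,T)(\pm1)=(U_\pm,T_\pm),\quad \int_{-1}^1\rho\,dy=2,
\end{equation}
with constants $p,\tau,q$. It is explicit. One has $\tau>0$ and $T=\Theta(u)$, where $\Theta$ is the parabola with $\Theta''=-\mu_0/\kappa_0$ and $\Theta(U_\pm)=T_\pm$, and $u$ follows by a quadrature. Let $u_*$ be the point of $[U_-,U_+]$ at which $\Theta$ is largest. This is the velocity of the hottest layer. The condition for instability is
\begin{equation}\label{S}
U_+-u_*>\sqrt{5T_+/3}\qquad\text{or}\qquad u_*-U_->\sqrt{5T_-/3}.
\end{equation}

Fix a sufficiently large $\beta$, depending on the wall data, and put
\[
M(y,v)=\frac{\rho}{(2\pi T)^{3/2}}e^{-|v-ue_1|^2/2T},\qquad
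m=\big(M^{3/4}+\delta^{3/4}\big)\jv^{-\beta},\qquad \delta=\eps^{20}.
\]
Let $X$ be the space of continuous functions on $[-1,1]\times\{v_2\ne0\}$ with $\|h\|_X=\sup|h|/m<\infty$. For fixed $\eps$ this norm is equivalent to $\sup\jv^\beta|h|$. We first need the planar flow at finite wall speed.

\begin{proposition}\label{prop-planar}
For small $\eps$, problem \eqref{BE} has a steady solution $F_\eps(y,v)\ge0$ with $\|F_\eps-M\|_X\le C\eps$. It is the only steady solution in $X$ with $\|F-M\|_X\le\eps^{7/8}$.
\end{proposition}

We call $\lambda$ an \emph{eigenvalue at wave number} $k\in\R$ if there is a nonzero $h\in X$ with
\[
(\lambda+ikv_1+v_2\partial_y)h=2\eps^{-1}Q(F_\eps,h),\qquad h|_{\gamma_-}=\mathcal Ph .
\]
The growth rate is $\sigma_\eps(k)=\sup\big(\{0\}\cup\{\Re\lambda:\lambda\text{ is an eigenvalue at }k\}\big)$. For $k>0$, define $\sigma_0(k)$ in the same way from the $L^2$ solutions of the linearized Euler system
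\begin{equation}\label{Euler}
\left\{\begin{aligned}
&(\lambda+iku)\varrho+ik\rho b_1+(\rho b_2)'=0, &&(\lambda+iku)b_1+u'b_2+ikP/\rho=0,\\
&(\lambda+iku)b_2+P'/\rho=0, &&(\lambda+iku)P+\tfrac53p\,(ikb_1+b_2')=0,
\end{aligned}\right.
\end{equation}
with $b_2(\pm1)=0$. Our first result identifies the limiting growth rate and its threshold.

\begin{theorem}\label{thm-1}
Let $U_-<U_+$ and $T_\pm>0$ be arbitrary.
\begin{enumerate}
\item[(a)] For every $k>0$, $\sigma_\eps(k')\to\sigma_0(k)<\infty$ as $(\eps,k')\to(0,k)$. In particular $\sigma_0$ is continuous.
\item[(b)] One has $\sigma_0(k)>0$ for some $k>0$ if and only if \eqref{S} holds.
\item[(c)] Let $T_\pm=1$ and $U_\pm=\pm\alpha$, so that \eqref{S} reads $\alpha>\sqrt{5/3}$. For every $\ell>0$ there are values of $\alpha$ arbitrarily close to $\sqrt{5/3}$ for which $\sigma_0(k)>0$ for some $k\in\frac{2\pi}\ell\mathbb N$.
\end{enumerate}
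\end{theorem}

The next two results concern the nonlinear problem.

\begin{theorem}\label{thm-2}
Suppose that $\sigma_0(k)>0$ for some $k\in\frac{2\pi}\ell\mathbb N$. Under \eqref{S} this holds for all sufficiently large $\ell$. Then there is $\sigma>0$ such that, for every sufficiently small $\eps$, problem \eqref{BE} has a solution $F\ge0$ on $-\infty<t\le0$ with
\[
F(0)\not\equiv F_\eps,\qquad \sup_x\|F(t,x)-F_\eps\|_X\le e^{\sigma t}\quad(t\le0).
\]
Thus $F_\eps$ is nonlinearly unstable: there are nonnegative solutions of the same mass that start arbitrarily close to $F_\eps$ in the weighted $L^\infty$ norm and reach a fixed positive distance from it in $L^1$.
\end{theorem}

\begin{theorem}\label{thm-3}
Assume \eqref{S} and let $\eps$ be sufficiently small. There are $k_*>0$, $c_*\in\R$, a sequence $(k_n,c_n)\to(k_*,c_*)$, and nonnegative solutions $F_n(x-c_nt,y,v)$ of \eqref{BE} with $\ell=2\pi/k_n$, which depend nontrivially on $x$ and satisfy $\sup_x\|F_n(x)-F_\eps\|_X\to0$.

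In particular, the steady problem with period $2\pi/k_n$, wall velocities $U_\pm-c_n$ and wall temperatures $T_\pm$ has the planar solution $F_\eps(y,v+c_ne_1)$ and the non-planar solution $F_n(x,y,v+c_ne_1)$, with the same mass.
\end{theorem}

\begin{remark}
(i) For $\ell=1$ and fixed $\eps$, \cite[Theorem 1.2]{CZ} gives exponential stability when $\alpha$ is small. Theorems \ref{thm-1}(c) and \ref{thm-2} show that a restriction on $\alpha$ is necessary in that same channel.

(ii) Condition \eqref{S} holds whenever $U_+-U_->\sqrt{5T_+/3}+\sqrt{5T_-/3}$. If $T_--T_+\ge\frac{\mu_0}{2\kappa_0}(U_+-U_-)^2$, then $u_*=U_-$ and the condition becomes $U_+-U_->\sqrt{5T_+/3}$. Heating one plate can therefore halve the critical relative speed.

(iii) When \eqref{S} fails, we show only that the growth rate of each mode tends to zero. We do not prove stability at fixed $\eps$. The distance reached in Theorem \ref{thm-2} may depend on $\eps$, and we do not determine $k_*$ or $c_*$.
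\end{remark}

We now describe the proofs. The linearized collision operator is symmetric only for the weight $1/M(y,v)$. Since the temperature varies by an arbitrary factor, particles from hot layers are not controlled by this weight in cold layers. Such tails are usually handled by Caflisch's decomposition~\cite{Caf}. We use instead the single weight $m$, which is Gaussian down to a floor that is a high power of $\eps$. It varies slowly on the scale of the mean free path, so it is suited to Guo's $L^2$--$L^\infty$ method~\cite{Guo}. Cutting off at the floor changes the energy identity only by negligible terms.

After multiplication by $T(y)$, the energy identity has just one term of order one that can feed a perturbation. This term contains the normal velocity $b_2$ as a factor, and conservation of mass makes $b_2$ compact. Hence a growing mode cannot disappear in the weak limit $\eps\to0$. This gives the convergence of the unstable spectrum without constructing viscous or Knudsen layers. For the analogous vanishing viscosity limit without walls, see \cite{SF}.

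For the Euler system we follow the classical idea of perturbing a neutral mode \cite{LL,DEH,Lin}, and complete it with a degree argument. The nonlinear instability is obtained from a Lyapunov series. The travelling waves come from a topological Hopf bifurcation argument in the spirit of \cite{AY,Ize}, applied at the upper end of the set of unstable wave numbers. It requires neither simplicity nor transversality.

Section \ref{sec-2} contains the collision estimates and Section \ref{sec-3} the linear theory. The planar flow is constructed in Section \ref{sec-4}. Sections \ref{sec-5} and \ref{sec-6} prove Theorem \ref{thm-1}, and Section \ref{sec-7} proves Theorems \ref{thm-2} and \ref{thm-3}.

\section{Preliminaries}\label{sec-2}

We use Carleman's representation~\cite{Car},
\begin{equation}\label{Carl}
Q_+(f,g)(v)=2\int_{\R^3}\frac{f(v')}{|v-v'|}\int_{E}g\,dE\,dv',
\end{equation}
where $E$ is the plane through $v$ orthogonal to $v'-v$. Estimates of the following kind go back to \cite{Car,Ark}.

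\begin{lemma}\label{lem-gain}
Let $\beta\ge10$, $\theta\in\{0,\frac34,\frac45\}$ and $m_\theta=M^\theta\jv^{-\beta}$. Uniformly in $y$,
\[
Q_+(m_\theta,m_\theta)\le C_\beta\jv m_\theta,\qquad
\limsup_{|v|\to\infty}\frac{Q_+(M,m_\theta)}{\jv m_\theta}\le\frac C\beta,
\]
where $C$ is independent of $\beta$.
\end{lemma}

\begin{proof}
We have $M(v')M(v_*')=M(v)M(v_*)\le CM(v)$. It therefore suffices to treat $\theta=0$, with $M$ replaced in the second estimate by a fixed Gaussian $\bar M\ge M^{1-\theta}$.

Since $|v'|^2+|v_*'|^2\ge|v|^2$, symmetry gives $Q_+(m_0,m_0)(v)\le2Q_+(m_0,m_0\mathbf 1_{|\cdot|\ge|v|/\sqrt2})(v)$. The plane integral in \eqref{Carl} is then at most $C_\beta\jv^{2-\beta}$, and the remaining integral is at most $C\jv^{-1}$. This proves the first estimate.

The squared distance from $E$ to the origin is at least $|v|^2-|v'|^2$. Hence
\[
\frac{Q_+(\bar M,m_0)}{\jv m_0}\le\frac{4\pi}{\beta-2}\int\bar M(v')\frac{\jv}{|v-v'|}\Big(\frac{\jv^2}{1+(|v|^2-|v'|^2)_+}\Big)^{\beta/2-1}dv'.
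\]
The last factor is at most $\langle v'\rangle^{\beta-2}$ and tends to $1$ as $|v|\to\infty$. The region $|v'|>|v|/2$ contributes $o(1)$, so the integral tends to $\int\bar M$.
\end{proof}

Let $Y=\jv X$, with $\|S\|_Y=\|\jv^{-1}S\|_X$. As $m=m_{3/4}+\delta^{3/4}m_0$ and $m_{3/4}\lesssim m_0$, the lemma gives
\begin{equation}\label{bil}
\|Q(g,h)\|_Y\lesssim\|g\|_X\|h\|_X ,
\end{equation}
and likewise for the gain and loss terms separately. Continuity of $Q(g,h)$ off $\{v_2=0\}$ follows by dominated convergence.

Choose $\nu_0>0$ with $\nu[M]\ge2\nu_0\jv$. We fix $\beta$, and then $N$, so large that for the three values of $\theta$
\begin{equation}\label{tail0}
2Q_+(M,m_\theta)+M\nu[m_\theta]\le\tfrac18\nu_0\jv m_\theta\qquad(|v|\ge N).
\end{equation}
Then there is $\eta_0>0$, independent of $\eps$, such that every real $F$ with $\|F-M\|_X\le\eta_0$ satisfies
\begin{equation}\label{tail}
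\begin{gathered}
\nu[F]\ge\nu_0\jv,\qquad \mathcal J_\pm F>0,\qquad F>0\quad(|v|\le N),\\
2Q_+(|F|,m)+|F|\nu[m]\le\tfrac14\nu[F]m\quad(|v|\ge N).
\end{gathered}
\end{equation}
We write $2Q(F,h)=-\nu[F]h+\mathcal K_Fh$. By \eqref{Carl}, $\mathcal K_F$ has the kernel
\begin{equation}\label{kernel}
\frac4{|v-v'|}\int_EF\,dE-2\pi|v-v'|F(v).
\end{equation}
As an element of $L^1(\langle v'\rangle^{-\beta}dv')$, it depends continuously on $(y,v)$ for $v_2\neq0$. When $F=M$ this holds for all $v$.

Let $Lf=-2M^{-1/2}Q(M,\sqrt Mf)$. We recall the classical facts \cite{CIP} that $L$ is self-adjoint, that its kernel is $\sqrt M\operatorname{span}\{1,v,|v|^2\}$, and that $\langle Lf,f\rangle\gtrsim|\mathbf P_1f|_2^2$. Here $\mathbf P_0$ is the orthogonal projection onto the kernel and $\mathbf P_1=I-\mathbf P_0$.

Regard $M$ as a function of $\p=(p,u,T)$, with $\rho=p/T$, and put $w=v-ue_1$. Then $v_2\partial_uM=A_1M$ and $v_2\partial_TM=A_2M$, where
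\[
A_1=\frac{w_1v_2}T,\qquad A_2=\frac{v_2}T\Big(\frac{|w|^2}{2T}-\frac52\Big).
\]
Both $A_jM$ are conservative. Let $B_j(\p,v)$ be the conservative solution of $-2Q(M,B_j)=A_jM$.

\begin{lemma}\label{lem-CE}
The $B_j$ are continuous in $v$ and smooth in $\p$. Along the profile \eqref{NS}, $B_j$ and each of its $\p$-derivatives is $O(m_{3/4})$.
\end{lemma}

\begin{proof}
Fix $y_0$ and $M_0=M(y_0)$. Let $Z$ be the space of continuous functions of $v$ that are $O(m_{4/5}(y_0))$. By \eqref{tail0} and \eqref{kernel}, $\nu[M_0]^{-1}\mathcal K_{M_0}$ is the sum of a compact operator and a strict contraction on $Z$. So $Q(M_0,\cdot):Z\to\jv Z$ is Fredholm of index zero. Its kernel is $\sqrt{M_0}\ker L$ and its range is conservative. It is therefore an isomorphism between the conservative subspaces. The functions $M$ and $A_jM$ are smooth in $\p$ near $\p(y_0)$ with values in $Z$, and hence so is $B_j$. Finally $M_0^{4/5}\lesssim M(y)^{3/4}$ for $y$ near $y_0$, and $[-1,1]$ is compact.
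\end{proof}

Both $B_j$ are odd in $v_2$, while $B_1$ is odd and $B_2$ is even in $w_1$. Thus $\int A_iB_j\,dv=0$ for $i\ne j$, and $d_j:=\int A_jB_j\,dv>0$. For any profile $\p(y)$ with constant $p$, the Chapman--Enskog term $F_1=-u'B_1-T'B_2$ satisfies
\begin{equation}\label{CE}
2Q(M,F_1)=v_2\partial_yM,
\end{equation}
\begin{equation}\label{flux}
\int v_2\Big(1,v_1,v_2,\frac{|v|^2}2\Big)F_1\,dv=-(0,\ \mu u',\ 0,\ \kappa T'+\mu uu'),\qquad \mu:=Td_1,\quad\kappa:=T^2d_2 .
\end{equation}
By scaling, $\mu$ and $\kappa$ are constant multiples of $\sqrt T$.

We pass from $X$ to $L^2$ by a truncation. Let $\chi=\chi_0(M/\delta)$, where $0\le\chi_0\le1$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Set
\[
\tilde h=\chi h/\sqrt M,\qquad \Lambda=|\log\eps|^{1/2}.
\]
On the support of $\chi$ we have $\jv\lesssim\Lambda$. Moreover
\begin{equation}\label{cut}
|\chi h|\lesssim m_{3/4}\|h\|_X,\qquad |(1-\chi)h|\lesssim\eps^{15}m_0\|h\|_X .
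\end{equation}
In particular $|\tilde h|_2\lesssim\|h\|_Y$. For a polynomial $\varphi$ in $v$ of degree at most four with bounded coefficients,
\begin{equation}\label{mom}
\int\varphi h\,dv=\langle\tilde h,\varphi\sqrt M\rangle+O(\eps^{15}\|h\|_Y).
\end{equation}

\begin{lemma}\label{lem-cut}
At every $y$,
\[
\big|2\widetilde{Q(M,h)}+L\tilde h\big|_2\lesssim\eps^5\|h\|_X,\qquad
\big|\widetilde{Q(g,h)}\big|_2\lesssim\Lambda|\tilde g|_2|\tilde h|_2+\eps^5\|g\|_X\|h\|_X .
\]
\end{lemma}

\begin{proof}
Split each of $g,h$ using $1=\chi+(1-\chi)$. We have $\chi M^{-1/2}\le\eps^{-10}$. By \eqref{cut} and Lemma \ref{lem-gain}, every term with $1-\chi$ inside $Q$ is $O(\eps^5\jv^{1-\beta})$ times the norms.

In the first estimate there remains $2(\chi-1)M^{-1/2}Q(M,\chi h)$. This is $O(M^{1/4}\jv^{1-\beta}\|h\|_X)$ and is supported where $M\le2\delta$.

In the second there remains $\chi\Gamma$, where $\Gamma=M^{-1/2}Q(\sqrt M\tilde g,\sqrt M\tilde h)$. The Cauchy--Schwarz inequality in $(v_*,\mathbf n)$ and $dv\,dv_*=dv'dv_*'$ give $|\jv^{-1}\Gamma|_2\lesssim|\tilde g|_2|\tilde h|_2$. Now use $\chi\jv\lesssim\Lambda$.
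\end{proof}

\section{Linear problem near the local Maxwellian}\label{sec-3}

In this section $F$ is real, $\|F-M\|_X\lesssim\eps$, and $\eps$ is small. We write $\nu=\nu[F]$ and consider
\begin{equation}\label{LP}
(\lambda+ikv_1+v_2\partial_y)h-2\eps^{-1}Q(F,h)=S,\qquad h|_{\gamma_-}=\mathcal Ph+r .
\end{equation}
Here $S\in Y$, and $r$ is continuous with $|r|_\infty:=\sup_{\gamma_-}|r|/m<\infty$.

\subsection{Fredholm property}

The solution of $(\lambda+ikv_1+v_2\partial_y+\nu/\eps)h=S$ with incoming value $r$ is
\begin{equation}\label{Duh}
\mathcal G(S,r)=e^{-\Phi(y,y_b)}r+\int_{y_b}^ye^{-\Phi(y,y')}S(y',v)\frac{dy'}{v_2},\qquad
\Phi(y,y')=\frac1{v_2}\int_{y'}^y\Big(\lambda+ikv_1+\frac\nu\eps\Big),
\end{equation}
where $y_b=-\operatorname{sgn}v_2$. The floor in the weight gives
\[
|\partial_y\log m|\lesssim\jv^2\min\{1,(M/\delta)^{3/4}\}\lesssim\Lambda^2 .
\]
For $\Re\lambda>-1$ and $|\Im k|<1$, the equation for $h/m$ therefore has damping at least $\nu/2\eps$. Hence
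\begin{equation}\label{G}
\|\mathcal G(S,r)\|_X\le|r|_\infty+2\eps\|S/\nu\|_X .
\end{equation}
Since multiplication by $v_1$ maps $X$ to $Y$, the resolvent identity shows that $\mathcal G$ is holomorphic in $(k,\lambda)$ in this region. Problem \eqref{LP} is equivalent to
\[
(I-\mathcal T)h=\mathcal G(S,r),\qquad \mathcal Th=\mathcal T_{k,\lambda}h:=\mathcal G(\eps^{-1}\mathcal K_Fh,\mathcal Ph).
\]

By \eqref{tail}, \eqref{bil} and \eqref{G},
\[
\|\mathcal Th\|_X\le(\tfrac12+C\eps)\|h\|_X+C\sup_{y,\,|v|\le N}|\mathcal K_Mh|+C\max_\pm|\mathcal J_\pm h| .
\]
The kernels of the functionals on the right form a compact subset of $L^1(\jv^{-\beta}dv)$. We approximate them by a finite set of functions $\psi_i\in C_c(\{v_2\ne0\})$, independent of $\eps$. With $\Pi h=(\int\psi_ih\,dv)_i$ this gives
\begin{equation}\label{key}
\|\mathcal Th\|_X\le\tfrac34\|h\|_X+C\|\Pi h\|_{L^\infty_y}.
\end{equation}

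\begin{lemma}\label{lem-Fred}
The operator $I-\mathcal T$ is Fredholm of index zero on $X$. For fixed $\eps$, it has a uniformly bounded inverse when $k\in\R$, $\Re\lambda\ge0$ and $|k|+|\lambda|$ is large. For each real $k$, the points of $\{\Re\lambda>-1\}$ at which it is not invertible are isolated.
\end{lemma}

\begin{proof}
The operator $\Pi\mathcal T$ maps $X$ boundedly into Lipschitz functions of $y$, so it is compact. By \eqref{key},
\[
\|h\|_X\lesssim\|(I-t\mathcal T)h\|_X+\|\Pi\mathcal Th\|_{L^\infty_y}\qquad(0\le t\le1).
\]
Each $I-t\mathcal T$ is thus semi-Fredholm, and its index equals the index at $t=0$.

If the second claim fails, there are $h_n$ with $\|h_n\|_X=1$, $(I-\mathcal T_{k_n,\lambda_n})h_n\to0$ and $|k_n|+|\lambda_n|\to\infty$. Let $\psi\in C_c(\{v_2>0\})$; the other half-space is treated in the same way. By \eqref{Duh}, $\int\psi\,\mathcal Th_n\,dv$ is made of integrals
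\[
\int e^{-(y-y')(\lambda_n+ik_nv_1)/v_2}\,g(v)\,dv,\qquad y'\le y .
\]
The boundary term has $y'=-1$, and the interior term is integrated over $y'$. By the continuity of the kernel \eqref{kernel}, the amplitudes $g$ lie in a compact subset of $C(\operatorname{supp}\psi)$. These integrals tend to zero uniformly for $y-y'$ bounded away from zero. This is clear if $\Re\lambda_n\to\infty$. If $\Re\lambda_n$ is bounded, it is the Riemann--Lebesgue lemma in the variables $(1/v_2,v_1/v_2)$.

So the interior term tends to zero uniformly in $y$, and the boundary term tends to zero at $y=1$. Since $\psi$ is arbitrary, $\mathcal J_+h_n\to0$, and likewise $\mathcal J_-h_n\to0$. The boundary terms now tend to zero uniformly in $y$ as well. Hence $\Pi h_n\to0$, which contradicts \eqref{key}. The last claim follows from the analytic Fredholm theorem.
\end{proof}

The same transport estimate gives positivity of nonlinear solutions.

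\begin{lemma}\label{lem-pos}
Let $F(t,x,y,v)$ be a real solution of the equation and boundary condition in \eqref{BE} for $-\infty<t\le0$. If $\sup_{t,x}\|F-M\|_X\le\eta_0$, then $F\ge0$.
\end{lemma}

\begin{proof}
Let $K=\sup\max\{-F,0\}/m$. By \eqref{tail}, $F>0$ on $\gamma_-$ and for $|v|\le N$. For $|v|>N$ we have $Q_+(F,F)\ge-2KQ_+(|F|,m)\ge-\frac14K\nu[F]m$. Integrating back to the wall as in \eqref{G} gives $F\ge-\frac12Km$. Hence $K=0$.
\end{proof}

\subsection{Uniform a priori estimates}

In this subsection $k\in\R$, $\Re\lambda\ge0$, $h\in X$ solves \eqref{LP}, and $f=\tilde h$. The constants do not depend on $k$ or $\lambda$.

\begin{lemma}\label{lem-Linf}
With the supremum taken over intervals $J\subset[-1,1]$ of length at most $\eps$,
\[
\|h\|_X\lesssim\mathcal N:=\eps^{-1/2}\sup_J\|f\|_{L^2(J\times\R^3)}+\eps\|S\|_Y+|r|_\infty .
\]
\end{lemma}

\begin{proof}
Let $\mathcal V$ be a compact subset of $\{v_2>0\}$, and let $0<s<1$. For small $\eps$, $\chi=1$ on $\mathcal V$. From $v_2\partial_y|h|\le\eps^{-1}|\mathcal K_Fh|+|S|$ we get
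\begin{equation}\label{up}
|h(y,v)|\le|h(y',v)|+C_{\mathcal V}\,s\,(\|h\|_X+\mathcal N)\qquad(v\in\mathcal V,\ 0\le y-y'\le s\eps).
\end{equation}
If $y\ge-1+s\eps$, we average over $y'$ and find
\[
\int_{\mathcal V}|h(y,v)|\,dv\le C_{\mathcal V}\big(s\|h\|_X+s^{-1/2}\mathcal N\big).
\]
The same argument applies to $v_2<0$. Apply this at the outgoing walls, taking first $\mathcal V$ large and then $s$ small. It gives $|\mathcal J_\pm h|\le\eta\|h\|_X+C_\eta\mathcal N$ for any fixed $\eta>0$.

If $y<-1+s\eps$, we use \eqref{up} with $y'=-1$, the boundary condition and this flux bound. Altogether $\|\Pi h\|_{L^\infty_y}\le\eta\|h\|_X+C_\eta\mathcal N$ for any fixed $\eta$. The lemma follows from \eqref{G} and \eqref{key}.
\end{proof}

Define the fluid moments of $h$ by
\[
\mathbf W[h]=(\varrho,b_1,b_2,P)=\int\Big(1,\frac{w_1}\rho,\frac{v_2}\rho,\frac{|w|^2}3\Big)h\,dv,
\]
and set
\[
\phi=T\partial_y\log M=u'w_1+T'\Big(\frac{|w|^2}{2T}-\frac52\Big),\qquad
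\zeta=\int\phi h\,dv,\qquad \mathcal Q=\int_{-1}^1\bar b_2\,\zeta\,dy .
\]

\begin{lemma}\label{lem-energy}
Suppose that $\int r|v_2|\,dv=0$ at each wall. Then
\begin{equation}\label{energy}
\Re\lambda\,\|f\|^2+\eps^{-1}\|\mathbf P_1f\|^2+|(I-P_\gamma)f|_{\gamma_+}^2
\lesssim|\mathcal Q|+\|\tilde S\|\|f\|+|r|_\infty^2+\eps^{1/2}\|f\|^2+\eps^4\|h\|_X^2,
\end{equation}
where $P_\gamma f=\sqrt M\,\mathcal J_\pm(\sqrt Mf)/\mathcal J_\pm M$ at $y=\pm1$.
\end{lemma}

\begin{proof}
We have $|\partial_y\chi|\lesssim\jv^2\mathbf 1_{\delta\le M\le2\delta}$. With Lemma \ref{lem-cut} this gives
\begin{equation}\label{feq}
(\lambda+ikv_1)f+\frac{v_2\partial_y(\sqrt Mf)}{\sqrt M}+\frac1\eps Lf=\frac2\eps\widetilde{Q(F-M,h)}+\tilde S+e,\qquad \sup_y|e|_2\lesssim\eps^4\|h\|_X .
\end{equation}
The profile takes the wall values, so $\mathcal M_\pm=M/\mathcal J_\pm M$ at $y=\pm1$. By \eqref{cut},
\begin{equation}\label{fbc}
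|f-P_\gamma f-\tilde r|_{\gamma_-}\lesssim\eps^5\|h\|_X .
\end{equation}
Multiply \eqref{feq} by $T\bar f$, integrate and take real parts.

The boundary term at $y=\pm1$ is $\frac12T_\pm(|f|_{\gamma_+}^2-|f|_{\gamma_-}^2)$. The projection $P_\gamma$ is orthogonal on $\gamma_+$, and $|P_\gamma f|_{\gamma_+}=|P_\gamma f|_{\gamma_-}$. The product of $\tilde r$ with $\sqrt M$ on $\gamma_-$ is $O(\eps^{15}|r|_\infty)$. By \eqref{fbc},
\[
|f|_{\gamma_+}^2-|f|_{\gamma_-}^2\ge|(I-P_\gamma)f|_{\gamma_+}^2-C|r|_\infty^2-C\eps^5\|h\|_X^2 .
\]

The interior transport term is $\frac12\iint v_2(\phi-T')|f|^2$. We have $|f|^2-|\mathbf P_0f|^2=\Re\,\overline{\mathbf P_1f}\,(f+\mathbf P_0f)$, so replacing $f$ by $\mathbf P_0f$ costs $O(\Lambda^3\|\mathbf P_1f\|\|f\|)$. Up to the errors in \eqref{mom}, $\mathbf P_0f=(b_2v_2/T+\psi)\sqrt M$ with $\psi\in\operatorname{span}\{1,w_1,|w|^2\}$, and $\zeta=\int\phi\psi M\,dv$. For such $\psi$,
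\[
\frac1T\int v_2^2(\phi-T')\psi M\,dv=\int\phi\psi M\,dv .
\]
Indeed, for $\psi=1,w_1,|w|^2$ both sides equal $-\rho T'$, $pu'$ and $0$ respectively. By parity in $v_2$, the contribution of $\mathbf P_0f$ is therefore $\Re\mathcal Q+O(\eps^{15}\|h\|_X^2)$.

Finally, $Q(F-M,h)$ is conservative. By \eqref{mom} and Lemma \ref{lem-cut}, its contribution is $O(\Lambda\|f\|\|\mathbf P_1f\|+\eps^5\|h\|_X^2)$. We conclude by the coercivity of $L$, Young's inequality and $\eps\Lambda^6\lesssim\eps^{1/2}$.
\end{proof}

\section{Construction of the planar flow}\label{sec-4}

In this section all functions are real. Let $F_a=M+\eps F_1$, built on the profile \eqref{NS}. We write $\mathcal AR=(S,r,\mathfrak m)$ if $R$ solves \eqref{LP} with $F=F_a$ and $k=\lambda=0$, and $\iint R\,dvdy=\mathfrak m$. The data are \emph{compatible} if $S$ is conservative and $\int r|v_2|\,dv=0$ at each wall. A solution with compatible data lies in
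\[
\mathcal X=\Big\{R\in X:\ v_2\partial_yR\in Y\text{ is conservative},\ \int v_2R\,dv=0\Big\}.
\]

To $R\in\mathcal X$ we attach a variation $\hat\p=(\hat p,\hat u,\hat T)$ of the profile:
\[
\hat p=\int v_2^2R\,dv,\qquad \hat u=\frac1{d_1}\Big\langle\tilde R,\frac{v_2B_1}{\sqrt M}\Big\rangle,\qquad \hat T=\frac1{d_2}\Big\langle\tilde R,\frac{v_2B_2}{\sqrt M}\Big\rangle .
\]
Here $\hat p$ is constant. By Lemma \ref{lem-CE}, $|\hat\p|\lesssim\|R\|_X$ and $|\hat\p'|\lesssim\|R\|_X+\|v_2\partial_yR\|_Y$. Put $R_0=\hat\p\cdot\partial_\p M$ and $R_1=R-R_0$. Then $\mathcal X$ is a Banach space with the norm
\[
\tn R=\|R\|_X+\eps\|v_2\partial_yR\|_Y+\|\hat\p\|_{H^1}+\eps^{-1/2}\|\tilde R_1\| .
\]

\begin{lemma}\label{lem-A}
For compatible data, $\mathcal AR=(S,r,\mathfrak m)$ has a unique solution, and
\[
\tn R\lesssim\mathcal D:=\|\tilde S\|+\eps\|S\|_Y+|r|_\infty+|\mathfrak m| .
\]
\end{lemma}

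\begin{proof}
Let $R$ be a solution and $f=\tilde R$. Set
\[
g=f-R_0/\sqrt M,\qquad \mathcal E=\eps^{-1/2}\|\mathbf P_1f\|+|(I-P_\gamma)f|_{\gamma_+},\qquad \mathcal D'=\mathcal D+\eps^2\|R\|_X .
\]

\noindent\textbf{Step 1. Control of $g$.} The functions $v_2\sqrt M$, $v_2^2\sqrt M$ and $v_2B_j/(d_j\sqrt M)$, $j=1,2$, are biorthogonal to $v_2\sqrt M/p$ and the three components of $\partial_\p M/\sqrt M$. The latter four span the part of $\ker L$ that is even in $v_3$. The products of $g$ with the first two functions are $O(\eps^{15}\|R\|_X)$, and its products with the other two vanish. Since $\mathbf P_1g=\mathbf P_1f$ and $|g-\tilde R_1|_2\lesssim\eps^5\|R\|_X$, it follows that
\begin{equation}\label{g}
|g|_2+|\tilde R_1|_2\lesssim|\mathbf P_1f|_2+\eps^5\|R\|_X .
\end{equation}

\noindent\textbf{Step 2. Equations for $\hat\p$.} Let $\hat F_1$ be the derivative of $F_1$ under the variation $\hat\p$ of the profile. Differentiating \eqref{CE} gives
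\[
v_2\partial_yR_0-2Q(F_1,R_0)=2Q(M,\hat F_1).
\]
Take the $L^2_v$ product of \eqref{feq} with $B_j/\sqrt M$, and insert $\sqrt Mf=R_0+\sqrt Mg$. Since $\langle g,v_2B_j/\sqrt M\rangle=0$ for all $y$, the transport term of $g$ equals $-\int v_2\sqrt Mg\,\partial_y(B_j/M)\,dv=O(|g|_2)$. We also use $L(B_j/\sqrt M)=A_j\sqrt M$, Lemma \ref{lem-cut} for $Q(F_1,R_1)$, and \eqref{mom}, \eqref{g}. The result is
\[
\Big|\int A_j(\hat F_1-\eps^{-1}R)\,dv\Big|\lesssim\Lambda|\mathbf P_1f|_2+|\tilde S|_2+\eps^4\|R\|_X .
\]
Both $\hat F_1$ and $R$ have zero mass flux, and $v_1v_2$ and $v_2|v|^2$ are combinations of $v_2,A_1,A_2$. The fluxes of $R$ are constant. So by \eqref{flux} there are constants $\hat\tau,\hat q$ with
\begin{equation}\label{LNS}
\mu\hat u'+\frac{\tau}{2T}\hat T=\hat\tau+E_1,\qquad
\kappa\hat T'+\frac{\kappa T'}{2T}\hat T+\tau\hat u+\hat\tau u=\hat q+E_2,\qquad \|E_j\|\lesssim\mathcal E+\mathcal D' .
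\end{equation}
At the walls, $P_\gamma f$ contributes nothing to $\hat u$ and $\hat T$, because $\int v_2B_j\,dv=0$. By \eqref{fbc},
\begin{equation}\label{LNSbc}
|\hat u(\pm1)|+|\hat T(\pm1)|\lesssim\mathcal E+\mathcal D' .
\end{equation}

\noindent\textbf{Step 3. The estimate.} Let $Z=\hat T-\Theta'(u)\hat u$. From \eqref{NS} we have $\kappa\Theta'=\mu(q-\tau u)/\tau$ and $\kappa\Theta''u'=-\tau$. System \eqref{LNS} then becomes
\[
\kappa Z'=\hat q-\frac q\tau\hat\tau+O(|E_1|+|E_2|),\qquad (\mu\hat u)'=\hat\tau-\frac\tau{2T}Z+E_1 .
\]
Divide the first equation by $\kappa$ and integrate over $(-1,1)$. With \eqref{LNSbc} this bounds its constant term, and then $\|Z\|_{H^1}$, by $C(\mathcal E+\mathcal D')$. The second equation bounds $\hat\tau$ and $\|\hat u\|_{H^1}$ in the same way. The mass condition reads
\[
\mathfrak m=\int_{-1}^1\Big(\frac{\hat p}T-\frac{p\hat T}{T^2}\Big)dy+O(\|g\|+\eps^{15}\|R\|_X)
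\]
and bounds $\hat p$. Hence $\|\hat\p\|_{H^1}+\|f\|\lesssim\mathcal E+\mathcal D'$.

Since $b_2=0$, \eqref{energy} gives $\mathcal E^2\lesssim\mathcal D'\|f\|+\mathcal D'^2+\eps^{1/2}\|f\|^2$. Thus $\mathcal E\lesssim\mathcal D'$. By Lemma \ref{lem-Linf} and \eqref{g},
\[
\|R\|_X\lesssim\|\hat\p\|_{L^\infty}+\eps^{-1/2}\|g\|+\mathcal D\lesssim\mathcal D+\eps^2\|R\|_X .
\]
So $\|R\|_X\lesssim\mathcal D$. The equation and \eqref{bil} bound $\eps\|v_2\partial_yR\|_Y$. This proves the estimate and uniqueness.

\noindent\textbf{Step 4. Existence.} By uniqueness, the mass is injective on $\ker(I-\mathcal T_{0,0})$, so this kernel has dimension $n\le1$. By Lemma \ref{lem-Fred}, the pairs $(S,r)$ for which \eqref{LP} is solvable have codimension at most $n$. They lie in the hyperplane $\iint S+\int_{\gamma_-}r|v_2|\,dv=0$. Hence they fill this hyperplane and $n=1$. Adding an element of the kernel adjusts the mass.
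\end{proof}

\begin{lemma}\label{lem-B}
The map $\mathcal B(R,R^\sharp)=\mathcal A^{-1}(\eps^{-1}Q(R,R^\sharp),0,0)$ satisfies $\tn{\mathcal B(R,R^\sharp)}\le\eps^{-2/3}\tn R\,\tn{R^\sharp}$ for small $\eps$.
\end{lemma}

\begin{proof}
Let $\tn R=\tn{R^\sharp}=1$, and write $Q(R,R^\sharp)=Q(R_1,R^\sharp)+Q(R_0,R_1^\sharp)+Q(R_0,R_0^\sharp)$. By \eqref{bil} and Lemmas \ref{lem-cut} and \ref{lem-A}, the first two terms contribute $O(\Lambda\eps^{-1/2})$.

For the third, let $W=\partial_\p^2M[\hat\p,\hat\p^\sharp]$. Differentiating $Q(M,M)=0$ twice gives $Q(R_0,R_0^\sharp)=-Q(M,W)$. The fluxes $\int v_2(1,v,|v|^2)M\,dv=(0,pe_2,0)$ are linear in $\p$, so those of $W$ vanish and $W\in\mathcal X$. We have
\[
\big(2\eps^{-1}Q(R_0,R_0^\sharp),0,0\big)=\mathcal AW-\Big(v_2\partial_yW-2Q(F_1,W),\ W|_{\gamma_-}-\mathcal PW,\ \iint W\Big).
\]
Recall that $H^1(-1,1)$ is an algebra and that $\eps\hat\p'$ and $\eps(\hat\p^\sharp)'$ are bounded. Therefore $\tn W\lesssim\eps^{-1/2}$, and the last triple is compatible with $\mathcal D\lesssim1$. So the third term contributes $O(\eps^{-1/2})$.
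\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-planar}]
By \eqref{CE}, $F_a+R$ is a steady solution if and only if
\[
R=R^a+\mathcal B(R,R),\qquad R^a=\eps\,\mathcal A^{-1}\big(Q(F_1,F_1)-v_2\partial_yF_1,\ \mathcal PF_1-F_1|_{\gamma_-},\ 0\big).
\]
These data are compatible by \eqref{NS} and \eqref{flux}, and $\tn{R^a}\lesssim\eps$ by Lemmas \ref{lem-CE} and \ref{lem-A}. By Lemma \ref{lem-B}, the contraction principle gives a unique solution in the ball $\tn R\le\frac14\eps^{2/3}$. It satisfies $\tn R\lesssim\eps$. Lemma \ref{lem-pos} shows that $F_\eps=F_a+R$ is nonnegative.

A steady solution with $\|F-M\|_X\le\eps^{7/8}$ satisfies $\tn{F-F_a}\lesssim\eps+\eps^{-1}\eps^{7/4}$, by Lemma \ref{lem-A} and \eqref{bil}. It therefore lies in the ball of uniqueness.
\end{proof}

The operator $I-2\mathcal B(R,\cdot)$ is invertible on $\mathcal X$. This has the following consequence.

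\begin{lemma}\label{lem-zero}
Let $F=F_\eps$, $k=\lambda=0$ and $r=0$. For conservative $S\in Y$, problem \eqref{LP} has a unique solution of zero mass, and $\|h\|_X\lesssim\|S\|_Y$.
\end{lemma}

\section{The inviscid eigenvalue problem}\label{sec-5}

In this section we prove parts (b) and (c) of Theorem \ref{thm-1}. Let $k>0$ and $\lambda=-ikc$, so that $\Re\lambda>0$ means $\Im c>0$. Put
\[
s=u-c,\qquad a^2=\tfrac53T,\qquad \varpi=\rho u' .
\]
By \eqref{NS}, $\varpi$ is a positive multiple of $\Theta(u)^{-3/2}$. Hence
\begin{equation}\label{sign}
(u-u_*)\,\varpi'>0\qquad\text{wherever }u\ne u_* .
\end{equation}
Set $b_2=ikV$ and $G=-\rho b_1$. The first equation in \eqref{Euler} determines $\varrho$, and the others are equivalent to
\begin{equation}\label{VG}
V'=\frac G\rho-\frac{sP}{\rho a^2},\qquad G'=\Big(\frac{\varpi'}s+k^2\rho\Big)V-\frac{\varpi P}{\rho a^2},\qquad P=sG-\varpi V .
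\end{equation}
This is a trace-free linear system for $(V,G)$. In terms of $\xi=V/s$ it reads
\begin{equation}\label{Pxi}
P'=k^2\rho s^2\xi,\qquad \xi'=\frac1\rho\Big(\frac1{s^2}-\frac1{a^2}\Big)P .
\end{equation}
Unless stated otherwise, $(V,G)$ is the solution with $(V,G)(-1)=(0,1)$. The eigenvalues are then the zeros of $V(1)$. From \eqref{Pxi},
\[
\Im(P\bar\xi)'=-2\Im c\;(u-\Re c)\Big(k^2\rho|\xi|^2+\frac{|P|^2}{\rho|s|^4}\Big),
\]
and so
\begin{equation}\label{left}
\Im(P\bar\xi)(1)<0\qquad\text{if }\Re c<U_-,\ \Im c>0 .
\end{equation}
In particular the holomorphic function $c\mapsto V(1)$ is not identically zero. Thus the eigenvalues with $\Re\lambda>0$ are isolated.

\subsection{The subsonic case}

The following argument adapts Blumen's~\cite{Blu}. From \eqref{VG},
\begin{equation}\label{GV}
(G\bar V)'=k^2\rho|V|^2+\frac{|G|^2}\rho+\frac{|P|^2}{\rho a^2}+\bar s\,\mathcal W,\qquad
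\mathcal W=\frac{\varpi'|V|^2}{|s|^2}-\frac{2\Re(P\bar G)}{\rho a^2}.
\end{equation}
Suppose that \eqref{S} fails. The concave function $\frac53\Theta(u)-(u-u_*)^2$ is nonnegative at $U_\pm$, so $|u-u_*|\le a$ everywhere. With \eqref{sign} this gives
\begin{equation}\label{posform}
\frac{|G|^2}\rho+\frac{|P|^2}{\rho a^2}+(u-u_*)\mathcal W\ge0 .
\end{equation}
Suppose that $\Im c>0$ and $V(1)=0$, and integrate \eqref{GV}. The imaginary part gives $\int\mathcal W=0$, so $\bar s$ may be replaced by $u-u_*$. Then \eqref{posform} forces $V\equiv0$. But $\rho V'(-1)=1-s^2/a^2\ne0$, because $s$ is not real. Hence $\sigma_0\equiv0$.

\subsection{The supersonic case}

Assume \eqref{S}. The reflection $(x,y)\mapsto(-x,-y)$ exchanges the plates, so we may assume $U_+-u_*>a(1)$. Then $u_*=u(y_*)$ with $-1\le y_*<1$.

\medskip
\noindent\textbf{Step 1. Extension to real $c$.} Let $\Xi(y)=-\int_y^1\varpi'/s$ and $H=G-\Xi V$. Writing $1/s=(\log s)'/u'$ and integrating by parts, we see that $c\mapsto\Xi\in L^2(-1,1)$ extends continuously to $\{\Im c\ge0,\ c\ne U_+\}$. The system for $(V,H)$ is trace-free and no longer contains $\varpi'/s$. Its coefficients are polynomials in $\Xi$ of degree at most two, so they depend continuously on $(k,c)$ in $L^1$. Hence $(V,H)\in C([-1,1])$ extends continuously to the same set of $c$ and is analytic in $k$. Note that $G(1)=H(1)$.

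Let $c=u(y_c)$ with $|y_c|<1$. On either side of $y_c$ the system \eqref{VG} is real, so $\Im(G\bar V)$ is constant there. It vanishes for $y<y_c$. Across $y_c$, $\Im\Xi$ jumps by $\pi\varpi'(y_c)/u'(y_c)$, while $V$ and $H$ are continuous. Therefore
\begin{equation}\label{jump}
\Im(P\bar\xi)(1)=\Im(G\bar V)(1)=\pi\frac{\varpi'(y_c)}{u'(y_c)}|V(y_c)|^2 .
\end{equation}

\noindent\textbf{Step 2. A neutral mode.} Take $c=u_*$. Then $\Xi$ is real, since either $y_*=-1$ or $\varpi'(y_*)=0$. Let $(V_+,H_+)$ be the solution equal to $(0,1)$ at $y=1$. With a dot denoting $\partial/\partial(k^2)$, both $(V,H)$ and $(V_+,H_+)$ satisfy
\begin{equation}\label{Sturm}
(V\dot H-H\dot V)'=\rho V^2 .
\end{equation}

We claim that $V_+(y_*)=0$ for an unbounded sequence of $k$. Consider the Hilbert space of functions $P$ on $(y_*,1)$ with $P(y_*)=0$ and squared norm $\int P'^2/(\rho s^2)$. On its unit ball $|P|\lesssim(y-y_*)^{3/2}$, so the form $\int\rho^{-1}(a^{-2}-s^{-2})P^2$ is compact. It is positive on nonzero functions supported near $y=1$, where $s>a$. Hence it has infinitely many positive eigenvalues $k^{-2}$. An eigenfunction gives a solution of \eqref{Pxi} with $\xi(1)=0$ and $\xi'\in L^1$. Then $s\xi$ is a nonzero multiple of $V_+$ and vanishes at $y_*$. This proves the claim.

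If $y_*=-1$, let $k_0$ be one of these wave numbers; then $V(1)=0$ at $k_0$. If $y_*>-1$, consider $H/V-H_+/V_+$ at $y_*$ as a function of $k$. By \eqref{Sturm}, both $H/V$ and $-H_+/V_+$ are meromorphic and increasing, so their poles cannot cancel. Between two consecutive poles the sum has a zero $k_0$. There the two solutions are proportional, so $V(1)=0$ and $V(y_*)\ne0$.

In both cases $P(1)=s(1)H(1)\ne0$ at $k_0$. By \eqref{Sturm}, $V(1)$ changes sign at $k_0$.

\medskip
\noindent\textbf{Step 3. An unstable mode.} The function $Z(k,c)=\xi(1)/P(1)$ is continuous for $(k,c)$ near $(k_0,u_*)$ with $\Im c\ge0$. It satisfies $\Im Z=-\Im(P\bar\xi)(1)/|P(1)|^2$.

For such $(k,c)$ with $c\in(U_-,U_+)$ we have $V(y_c)\ne0$. If $y_*>-1$, this holds by continuity. If $y_*=-1$, note that $V'=gV+\rho^{-1}(1-s^2/a^2)H$ with $g$ bounded in $L^2$. Hence $V(y_c)/(y_c+1)\to1/\rho(-1)$ as $c\downarrow U_-$, uniformly for $k$ near $k_0$.

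Choose $\eta_1\gg\eta_2\gg\eta_3>0$ successively small, and consider the rectangle
\[
|k-k_0|\le\eta_1,\qquad|\Re c-u_*|\le\eta_2,\qquad\Im c=\eta_3 .
\]
By Step 2, $\Re Z$ has opposite strict signs on the sides $k=k_0\pm\eta_1$. By \eqref{sign} and \eqref{jump}, $\Im Z<0$ on the side $\Re c=u_*+\eta_2$. On the side $\Re c=u_*-\eta_2$ we have $\Im Z>0$. This follows from \eqref{sign} and \eqref{jump} if $y_*>-1$, and from \eqref{left} if $y_*=-1$. By the Poincar\'e--Miranda theorem, $Z$ vanishes in the rectangle. This gives an eigenvalue with $\Re\lambda=k\eta_3>0$ and completes the proof of Theorem \ref{thm-1}(b).

\begin{proof}[Proof of Theorem \ref{thm-1}(c)]
Here $u_*=0$ and $y_*=0$. At $c=0$ the coefficients of \eqref{VG} are smooth and depend analytically on $\alpha$, and $(V(-y),-G(-y))$ is also a solution. Constancy of the Wronskian gives $V(1)=2V(0)G(0)$.

Let $\alpha_s=\sqrt{5/3}<\alpha_1$, and let $\vartheta(\alpha,k)$ be a continuous argument of $V(0)+iG(0)$. It increases with $k$ by \eqref{Sturm}. By the claim in Step 2 and the symmetry, $\vartheta(\alpha_1,k)\to\infty$ as $k\to\infty$. At $\alpha=\alpha_s$, \eqref{GV} and \eqref{posform} give $G(1)V(1)>0$ for all $k>0$. Hence $V(0)G(0)\ne0$ and $\vartheta(\alpha_s,\cdot)$ is bounded.

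Fix a large $k\in\frac{2\pi}\ell\mathbb N$. Then $G(0)$ takes both signs as $\alpha$ ranges over $(\alpha_s,\alpha_1)$. By analyticity it changes sign at an isolated zero $\alpha_0$. There $V(0)\ne0$ and $V(1)$ changes sign. Step 3, with $\alpha$ in place of $k$ as the real parameter, gives an unstable mode at this $k$ for some $\alpha$ near $\alpha_0$.
\end{proof}

\section{Convergence of the unstable spectrum}\label{sec-6}

From now on $F=F_\eps$ in \eqref{LP}. Write \eqref{Euler} as $(\lambda+\mathsf E_k)\mathbf W=0$, with $\mathbf W\in L^2$ and $b_2\in H_0^1$.

\begin{lemma}\label{lem-comp}
Let $\eps_n\to0$, $k_n\to k>0$ and $\Re\lambda_n\ge\sigma>0$. Let $h_n$ solve \eqref{LP} with these parameters, source $S_n$ and $r=0$. Assume that $\|\tilde h_n\|+\|S_n\|_Y$ is bounded.
\begin{enumerate}
\item[(i)] If $\lambda_n\to\lambda$ and $\mathbf W[S_n]\to\mathbf S$ in $L^2$, then a subsequence of $\mathbf W[h_n]$ converges weakly in $L^2$ to a solution of $(\lambda+\mathsf E_k)\mathbf W=\mathbf S$.
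\item[(ii)] Suppose that $\|S_n\|_Y\to0$. If $|\lambda_n|\to\infty$, or if $\lambda_n\to\lambda$ and $\lambda$ is not an eigenvalue of \eqref{Euler}, then $\|\tilde h_n\|\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $n$. Lemma \ref{lem-Linf} gives $\|h\|_X\lesssim\eps^{-1/2}$. By \eqref{mom}, the moments of $h$ agree with those of $\sqrt M\tilde h$ up to $O(\eps^{14})$, and they are bounded in $L^2$. Then \eqref{energy} gives
\begin{equation}\label{red}
\|\mathbf P_1\tilde h\|\lesssim\eps^{1/2},\qquad \sigma\|\tilde h\|^2\lesssim|\mathcal Q|+\|S\|_Y+\eps^{1/2}.
\end{equation}
If $\varphi(y,\cdot)$ is a collision invariant depending smoothly on $y$, then
\begin{equation}\label{cons}
\lambda\int\varphi h\,dv+\partial_y\int v_2\varphi h\,dv=\int(v_2\partial_y\varphi-ikv_1\varphi)h\,dv+\int\varphi S\,dv .
\end{equation}
The choice $\varphi=1$ gives $\|b_2'\|\lesssim1+|\lambda|$. The boundary condition gives $b_2(\pm1)=0$.

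For (i), take $\varphi=1,w_1,v_2,|w|^2/3$ in \eqref{cons} and pass to a weak limit of $\tilde h$. This limit lies in $\ker L$ by \eqref{red}. The limits of $\int w_iw_jh\,dv$ and $\frac13\int w_j|w|^2h\,dv$ are therefore $P\delta_{ij}$ and $\frac53pb_j$, and we obtain the Euler system. Since $b_2$ is bounded in $H_0^1$, it converges strongly in $L^2$ and keeps its boundary values.

For (ii), it suffices by \eqref{red} to show that $\mathcal Q\to0$. If $\lambda_n\to\lambda$, every limit in (i) vanishes. So $b_2\to0$ strongly and $\mathcal Q\to0$. If $|\lambda_n|\to\infty$, take $\varphi=\phi$ in \eqref{cons}, multiply by $\bar b_2$ and integrate by parts. Since $v_2\phi=T(u'A_1+T'A_2)$, the function $v_2\phi\sqrt M$ is orthogonal to $\ker L$. Hence $\|\int v_2\phi h\,dv\|\lesssim\eps^{1/2}$, and
\[
|\lambda||\mathcal Q|\lesssim1+\eps^{1/2}\|b_2'\|\lesssim1+\eps^{1/2}|\lambda| .
\]
Again $\mathcal Q\to0$.
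\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1}(a)]
Let $\eps_n\to0$ and $k_n\to k$. Suppose first that $\lambda_n$ are eigenvalues with $\Re\lambda_n\ge\sigma>0$. By Lemma \ref{lem-Linf} their eigenfunctions have $\tilde h_n\ne0$, so we may normalize $\|\tilde h_n\|=1$. By Lemma \ref{lem-comp}(ii), the $\lambda_n$ are bounded and all their limit points are Euler eigenvalues. Hence $\limsup\sigma_{\eps_n}(k_n)$ is finite and at most $\sigma_0(k)$.

Conversely, let $\lambda_0$ be an Euler eigenvalue with $\Re\lambda_0>0$. Its eigenfunction $\mathbf W_0$ is smooth by \eqref{VG}. Let $D\subset\{\Re\lambda>0\}$ be a closed disc centred at $\lambda_0$ that contains no other Euler eigenvalue. We claim that $D$ contains a Boltzmann eigenvalue for all large $n$.

Suppose that this fails along a subsequence. Let $S\in\sqrt M\ker L$ satisfy $\mathbf W[S]=\mathbf W_0$, so that $\|S\|_Y\lesssim1$. By Lemma \ref{lem-Fred}, problem \eqref{LP} with this $S$ and $r=0$ has a solution $h_n(\lambda)$ that is holomorphic near $D$. The norms $\|\tilde h_n(\lambda)\|$ are bounded uniformly in $n$ and $\lambda\in\partial D$. Otherwise, dividing by the norm would contradict Lemma \ref{lem-comp}(ii). By the maximum principle they are uniformly bounded on $D$.

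For $\lambda\in D\setminus\{\lambda_0\}$, the only solution of $(\lambda+\mathsf E_k)\mathbf W=\mathbf W_0$ is $\mathbf W_0/(\lambda-\lambda_0)$. By Lemma \ref{lem-comp}(i) it is the weak limit of $\mathbf W[h_n(\lambda)]$. Its norm is then bounded independently of $\lambda$, which is absurd. This proves the claim. Shrinking $D$ gives $\liminf\sigma_{\eps_n}(k_n)\ge\sigma_0(k)$.
\end{proof}

\section{Nonlinear instability and travelling waves}\label{sec-7}

In this section $\eps$ is small and fixed, and constants may depend on it. When $\lambda$ is not an eigenvalue at $k$, we write $\mathcal R_{k,\lambda}=(I-\mathcal T_{k,\lambda})^{-1}\mathcal G(\cdot,0):Y\to X$.

\subsection{Nonlinear instability}

\begin{proof}[Proof of Theorem \ref{thm-2}]
Under \eqref{S}, $\sigma_0$ is positive on an interval by Theorem \ref{thm-1}. This interval meets $\frac{2\pi}\ell\mathbb N$ when $\ell$ is large.

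Let $\bar\sigma=\sup\{\sigma_\eps(k):k\in\frac{2\pi}\ell\mathbb Z\}$. By Theorem \ref{thm-1}(a), $\bar\sigma\ge\sigma$ for some $\sigma>0$ independent of small $\eps$. By Lemma \ref{lem-Fred}, $\bar\sigma=\Re\lambda$ for some eigenvalue $\lambda$ at some $k\in\frac{2\pi}\ell\mathbb Z$. Choose its eigenfunction $h$ so that $\Re(e^{ikx}h)\not\equiv0$. The same lemma shows that $\mathcal R_{k',\lambda'}$ is uniformly bounded for $k'\in\frac{2\pi}\ell\mathbb Z$ and $\Re\lambda'\ge2\bar\sigma$.

For pairs $\mathbf j=(j_1,j_2)$ of nonnegative integers, put $|\mathbf j|=j_1+j_2$, $k_{\mathbf j}=(j_1-j_2)k$ and $\lambda_{\mathbf j}=j_1\lambda+j_2\bar\lambda$. We look for
\[
F=F_\eps+\sum_{|\mathbf j|\ge1}e^{\lambda_{\mathbf j}t+ik_{\mathbf j}x}h_{\mathbf j},
\]
where $h_{(1,0)}=sh$, $h_{(0,1)}=s\bar h$ and
\[
h_{\mathbf j}=\eps^{-1}\mathcal R_{k_{\mathbf j},\lambda_{\mathbf j}}\sum_{\mathbf j'+\mathbf j''=\mathbf j}Q(h_{\mathbf j'},h_{\mathbf j''})\qquad(|\mathbf j|\ge2).
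\]
By \eqref{bil}, the right side is a bounded quadratic map on absolutely summable sequences in $X$. For small $s>0$ the contraction principle gives a solution with $\sum_{|\mathbf j|\ge2}\|h_{\mathbf j}\|_X\le Cs^2$.

The series converges uniformly for $t\le0$, so $F$ satisfies the equation along characteristics and the boundary condition. It is real because $h_{(j_2,j_1)}=\overline{h_{(j_1,j_2)}}$. Moreover
\[
\sup_x\big\|F-F_\eps-2s\Re(e^{\lambda t+ikx}h)\big\|_X\le Cs^2e^{2\bar\sigma t}.
\]
For small $s$ this gives the stated bound and $F(0)\not\equiv F_\eps$, and Lemma \ref{lem-pos} gives $F\ge0$. The mass is conserved and tends to that of $F_\eps$ as $t\to-\infty$, so the two are equal. The translates $F(t-n)$, $0\le t\le n$, prove the last assertion.
\end{proof}

\subsection{Travelling waves}

We need the following instance of the obstruction that underlies topological Hopf bifurcation \cite{AY,Ize}. We include a proof.

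\begin{lemma}\label{lem-top}
Let the circle act on the unit sphere $\mathbb S\subset\C^n$ by $z_l\mapsto e^{ij_l\theta}z_l$, with positive integers $j_l$ and $j_1=1$. Let $\mathbb D$ be the closed unit disc and $\mathsf w\ne0$ an integer. The map $(e^{i\vartheta},z)\mapsto(e^{i\mathsf w\vartheta}z_1,z_2,\dots,z_n)$ on $\partial\mathbb D\times\mathbb S$ has no continuous extension $\Psi:\mathbb D\times\mathbb S\to\mathbb S$ that is equivariant in $z$.
\end{lemma}

\begin{proof}
By approximation and averaging we may assume that $\Psi$ is smooth. Let $\mathsf a=\sum_lj_l^{-1}\Im(\bar z_l\,dz_l)$ on $\mathbb S$, and let $\mathsf b=\Psi^*\mathsf a$. Let $\iota$ be contraction with the generator of the action. Then $\iota\mathsf a=\iota\mathsf b=1$ and $\iota\,d\mathsf a=\iota\,d\mathsf b=0$. Also $(d\mathsf a)^n=(d\mathsf b)^n=0$, since $\dim\mathbb S=2n-1$. The form
\[
\Upsilon=\mathsf a\wedge\mathsf b\wedge\sum_{l=0}^{n-1}(d\mathsf a)^l\wedge(d\mathsf b)^{n-1-l}
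\]
satisfies $\iota\,d\Upsilon=(d\mathsf a)^n-(d\mathsf b)^n=0$. As $d\Upsilon$ has top degree and the generator has no zero, $d\Upsilon=0$.

On the boundary, $\mathsf b=\mathsf a+\mathsf w|z_1|^2d\vartheta$, so $\Upsilon=n\mathsf w|z_1|^2\,\mathsf a\wedge d\vartheta\wedge(d\mathsf a)^{n-1}$. Its integral is nonzero because $\mathsf a\wedge(d\mathsf a)^{n-1}$ is a volume form on $\mathbb S$. This contradicts Stokes' theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-3}]
Write $\lambda=-i\omega$ and $\mathbf q=(k,\omega)$, so that $\Re\lambda=\Im\omega$. Let $\Sigma$ be the set of real $\mathbf q$ with $k>0$ for which $\lambda$ is an eigenvalue at $k$. It is bounded by Lemma \ref{lem-Fred}.

\medskip
\noindent\textbf{Step 1. Local determinants.} Let $I-\mathcal T$ have a kernel of dimension $n\ge1$ at $\mathbf q_0$, with $k_0$ real and $\Im\omega_0\ge0$. Choose a bounded map $\pi_+:X\to\C^n$ that is injective on the kernel, and $\pi_-:\C^n\to X$ whose image complements the range. For complex $\mathbf q$ near $\mathbf q_0$, the system
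\begin{equation}\label{Gru}
(I-\mathcal T)h+\pi_-\zeta=g,\qquad\pi_+h=z
\end{equation}
is uniquely solvable for $(h,\zeta)$. When $g=0$, write $\zeta=A(\mathbf q)z$. Then $d=\det A$ is holomorphic and vanishes exactly where $I-\mathcal T$ is not invertible. By Lemma \ref{lem-Fred}, $d(k_0,\cdot)\not\equiv0$.

By Rouch\'e's theorem, the set $\{k>0:\sigma_\eps(k)>0\}$ is open. It is nonempty by Theorem \ref{thm-1} and bounded by Lemma \ref{lem-Fred}. Let $k_*$ be its supremum, so that
\begin{equation}\label{stab}
\sigma_\eps(k)=0\qquad(k\ge k_*).
\end{equation}
Unstable eigenvalues are bounded. Hence there is $\mathbf q_*=(k_*,\omega_*)\in\Sigma$ that is a limit of unstable pairs $(k,\omega)$ with $k<k_*$.

\medskip
\noindent\textbf{Step 2. Points of $\Sigma$ with $k\ge k_*$ are isolated.} Otherwise, choose an accumulation point $\mathbf q_0$ of $\Sigma$ with $k_0\ge k_*$ maximal. The germs at $\mathbf q_0$ of $d$ and of $d^*(\mathbf q)=\overline{d(\bar{\mathbf q})}$ have a non-isolated common zero in $\C^2$. They therefore have a nontrivial greatest common divisor, which we normalize as a Weierstrass polynomial in $\omega$. By uniqueness of this normalization, its coefficients are real for real $k$.

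For real $k$ slightly larger than $k_0$, its roots are thus symmetric under conjugation. By \eqref{stab} none has positive imaginary part, so all are real. Hence $\Sigma$ contains a point over every such $k$. It then has accumulation points with $k>k_0$, a contradiction.

\medskip
\noindent\textbf{Step 3. Winding numbers.} The set $J=\{j\ge1:j\mathbf q_*\in\Sigma\}$ is finite and contains $1$. For $j\in J$, let $A_j(\mathbf q)$ be the matrix of Step 1 based at $j\mathbf q_*$ and evaluated at $j\mathbf q$. Let $D=[k_-,k_+]\times[\omega_*-\eta,\omega_*+\eta]$. We choose $\eta$ small, and then $k_-<k_*<k_+$ close to $k_*$, so that:
\begin{itemize}
\item $\det A_j\ne0$ on $\partial D$ and on $[k_-,k_+]\times\{\omega\in\C:|\omega-\omega_*|=\eta\}$, for $j\in J$;
\item $2k_->k_*$, and $\det A_1(k_-,\cdot)$ has a zero in $D_+=\{|\omega-\omega_*|<\eta,\ \Im\omega>0\}$;
\item $\mathcal R_{jk,-ij\omega}$ is uniformly bounded for $\mathbf q\in D$ and $j\ge1$, $j\notin J$.
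\end{itemize}
This is possible by Steps 1 and 2 and Lemma \ref{lem-Fred}.

The boundary of $[k_-,k_+]\times D_+$ consists of $D$, two half-discs, and a curved part on which $\det A_j$ has no zero. So the winding number of $\det A_j$ along $\partial D$ is, up to sign, the difference between the numbers of zeros of $\det A_j(k_\pm,\cdot)$ in $D_+$. By \eqref{stab}, it is some $\mathsf w\ne0$ for $j=1$ and is zero for $j\ge2$.

\medskip
\noindent\textbf{Step 4. The nonlinear problem.} We look for
\[
F=F_\eps+\sum_{j\in\mathbb Z}e^{ij(kx-\omega t)}h_j,\qquad h_{-j}=\bar h_j,\qquad\sum_j\|h_j\|_X<\infty,\qquad \mathbf q\in D .
\]
Put $N_j=\eps^{-1}\sum_lQ(h_l,h_{j-l})$, which is conservative. Given a small $z=(z^j)_{j\in J}$, we impose the following equations.
\begin{itemize}
\item $h_0$ is the solution given by Lemma \ref{lem-zero} with $S=N_0$.
\item $h_j=\mathcal R_{jk,-ij\omega}N_j$ for $j\ge1$, $j\notin J$.
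\item For $j\in J$, $(h_j,\zeta^j)$ solves \eqref{Gru} at $j\mathbf q$ with $g=\mathcal G(N_j,0)$ and $\pi_+h_j=z^j$.
\end{itemize}
The linear operators here are uniformly bounded, and each is continuous in $\mathbf q$. Together they act strongly continuously on summable sequences. The contraction principle gives a unique small solution, continuous in $(\mathbf q,z)$, with
\[
\zeta^j=A_j(\mathbf q)z^j+O(|z|^2).
\]
By uniqueness and translation invariance in $x$, the map $z\mapsto\zeta$ commutes with the action $z^j\mapsto e^{ij\theta}z^j$.

Fix a small $s>0$, and suppose that $\zeta\ne0$ on $D\times\{|z|=s\}$. Then $\zeta/|\zeta|$ is an equivariant map into the sphere. On $\partial D$ it is equivariantly homotopic to the normalization of $(A_jz^j)_j$. Loops of invertible complex matrices are classified by the winding number of the determinant. By Step 3, the boundary map is therefore equivariantly homotopic to the map in Lemma \ref{lem-top}. This contradicts that lemma.

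So $\zeta=0$ at some $(\mathbf q,z)$ with $\mathbf q\in D$ and $|z|=s$. The corresponding $F$ solves \eqref{BE} with $\ell=2\pi/k$, and it has the right mass because $h_0$ has zero mass. It is a wave of speed $c=\omega/k$. It depends on $x$ because $z\ne0$. It satisfies $\sup_x\|F-F_\eps\|_X\le Cs$, and it is nonnegative by Lemma \ref{lem-pos}. Shrinking $D$ to $\mathbf q_*$ and letting $s\to0$ gives the required sequence, with $c_*=\omega_*/k_*$. The last assertion of the theorem follows from Galilean invariance.
\end{proof}

\end{document}
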